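\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\AQ}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
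\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On algebraic twists of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rankin--Selberg coefficients on $\GL_n\times\GL_n$ do not correlate with a large class of trace functions of prime or squarefree modulus $q$, once the sum has length $q^{n(n-1)/2+\eta}$. For every $n\geq2$ this passes the arithmetic progression range, and gives a level of distribution larger than $2/(n^2+1)$.
\end{abstract}

\maketitle

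\section{Introduction}

Let $L(\Pi,s)=\sum_m\lambda_\Pi(m)m^{-s}$ be an automorphic $L$-function of degree $D$, let $K$ be a trace function modulo $q$ and let $V$ be a test function. One would like to know how small $X$ can be in the estimate
\begin{equation}\label{goal}
\mcC_V(X;\Pi,K):=\sum_{m\geq1}\lambda_\Pi(m)K(m)V\Big(\frac mX\Big)\ll Xq^{-\delta}.
\end{equation}
Lin and Michel \cite{LM2} single out two thresholds.
\begin{itemize}
\item[--] The \emph{convexity range} $X=q^{D/2}$, which for a Dirichlet character $K$ is the range relevant to subconvexity.
\item[--] The \emph{arithmetic progression} (a.p.) \emph{range} $X=q^{(D-1)/2}$. The functional equation and Deligne's bound give $\lambda_\Pi$ the level of distribution $2/(D+1)$. To do better one needs \eqref{goal} slightly below this range, for the hyper-Kloosterman sum $K=\Kl_D$.
\end{itemize}

For prime $q$, \eqref{goal} is known when $X\geq q^{3/4+\eta}$ on $\GL_2$ \cite{FKM}, when $X\geq q^{4/3+\eta}$ on $\GL_3$ \cite{KLMS}, and when $X\geq q^{11/4+\eta}$ on $\GL_2\times\GL_3$ \cite{LMS}. All three exponents lie strictly between the two thresholds. They can be lowered when $q$ has a factor of convenient size \cite{LM1,LM2}. The results of \cite{FI,KMS,KLM,Zhu} pass the a.p.\ range, but they depend on $L(\Pi,s)$ being divisible by $\zeta(s)$. The difficulty of doing without such a convolution structure is stressed in \cite{LM2}.

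In this paper we pass the a.p.\ range for $\GL_n\times\GL_n$, for every $n\geq2$. No factorization of the $L$-function or of the modulus is needed. Our setting is as follows.
\begin{itemize}
\item We fix unitary cuspidal automorphic representations $\pi,\pi'$ of $\GL_{n,\Qq}$ of level $1$, with arbitrary archimedean components, and we put
$$\nu=\frac{n(n-1)}2.$$
\item The modulus $q$ is squarefree, for instance prime.
\item The function $V$ is smooth and supported in $[1,2]$.
\item The function $K$ is admissible in the following sense.
\end{itemize}

\begin{definition}\label{admissible}
Let $\mcF$ be an $\ell$-adic sheaf which is lisse on a dense open subset of $\mathbb G_{m,\Ff_p}$, geometrically irreducible and pure of weight $0$. We call $\mcF$ admissible if
\begin{enumerate}
\item[(a)] it is ramified at some point of $\Gm(\ov\Ff_p)$, or
\item[(b)] the Lie algebra of its geometric monodromy group is simple and acts irreducibly.
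\end{enumerate}
A function $K$ modulo $q$ is admissible, of complexity $\leq C$, if $K(m)=\prod_{p|q}K_p(m)$, where $K_p$ is the trace function, extended by zero, of an admissible sheaf of conductor $\leq C$ in the sense of \cite{FKM}.
\end{definition}

By \cite[Thm.\ 11.1]{Katz}, the Kloosterman sheaves of rank $\geq2$ satisfy (b). The functions $\chi(x+1)$, for $\chi\neq1$, and $e(\ov{x+1}/p)$ fall under (a). Admissibility and complexity are unchanged if $K(m)$ is replaced by $K(bm)$ with $(b,q)=1$.

\begin{theorem}\label{mainthm}
Let $\pi,\pi',q,V$ be as above, let $K$ be admissible of complexity $\leq C$, and let $0<\eta\leq1$. For
$$X\geq q^{n(n-1)/2+\eta}$$
we have
$$\sum_{m\geq1}\lambda_{\pi\times\pi'}(m)K(m)V\Big(\frac mX\Big)\ll\|V\|_{C^A}\,Xq^{-\delta},\qquad\delta=c(n)\eta^2.$$
Here $c(n)>0$, and $A$ and the implied constant depend only on $\pi,\pi',C,\eta$.
\end{theorem}

\begin{remark}
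(a) Here $D=n^2$, so the a.p.\ range is passed by a factor $q^{(n-1)/2-\eta}$. For $n=2$ the two thresholds are $q^2$ and $q^{3/2}$, and the theorem applies from $q^{1+\eta}$ on. For comparison, the analogous range for analytic twists in \cite{HSZ} is $X\geq t^{8/5+\eta}$. For $n\geq3$ we know of no bound \eqref{goal} for such twists in the literature, even in the convexity range.

(b) Dirichlet characters are not admissible, so the theorem is not a subconvexity statement. It also says nothing about the standard $L$-function of a $\GL_3$ cusp form. For that $L$-function the problem of passing the a.p.\ range, raised in \cite{LM2}, remains open.
\end{remark}

Taking for $K$ a hyper-Kloosterman sum, we obtain the following.

\begin{corollary}\label{maincor}
There is $\delta=\delta(n)>0$ such that, for all squarefree
$$q\leq X^{\frac2{n^2+1}+\delta}$$
and all $(a,q)=1$, we have
$$\sum_{m\equiv a\bmod q}\lambda_{\pi\times\pi'}(m)V\Big(\frac mX\Big)-\frac1{\varphi(q)}\sum_{(m,q)=1}\lambda_{\pi\times\pi'}(m)V\Big(\frac mX\Big)\ll_{\pi,\pi',V}\Big(\frac Xq\Big)^{1-\delta}.$$
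\end{corollary}

The Ramanujan--Petersson conjecture is not assumed. For $n=2$, $\pi=\pi'$ and $q$ prime, the level $2/5+1/260$ was obtained under that conjecture in \cite{KLM}, using the factor $\zeta(s)$. If $f\neq g$ are normalized holomorphic cuspidal eigenforms of level $1$, then $f\boxtimes g$ is cuspidal on $\GL_4$ \cite{Ram}. The corollary thus provides cusp forms of level $1$ on $\GL_4$ whose level of distribution to prime moduli exceeds $2/5$.

\subsection*{Principle of the proof}
As in \cite{MV}, we start from a period. We insert vectors from the Steinberg representation $\St$ of $\GL_n(\Zz/q\Zz)$ into the Rankin--Selberg integral. This bounds $\mcC_V/X$ by an average of matrix coefficients $|\ip{\sK_ex}y|$. Here $\sK_e$ is an explicit operator on $\St$, the vector $e\in\Zz^n$ runs over a box of side $(X/q^\nu)^{1/n}$, and the unit vectors $x,y$ are unknown but independent of $e$.

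The box is far too small to be completed. We exploit instead that the $\sK_e$ do not commute. The central result, Proposition \ref{sqroot}, says that a long word in the $\sK_e$ has bounded trace outside a subvariety of large codimension. A small box rarely meets such a subvariety, so the average of $\sK_e\otimes\ov{\sK}_e$ over the box has very few large singular values. On the other hand, a single bad pair $(x,y)$ would produce many, by translation under $\SL_n(\Zz)$. Playing a trace against a multiplicity in this way is an idea of Sarnak and Xue \cite{SX}.

To prove Proposition \ref{sqroot} we use the observation of Xu \cite{Xu}, in the general form given in \cite{FKMS}, that moment bounds imply stratification. The moments are governed by an operator of the kind studied for quantum tensor product expanders \cite{HH}. Admissibility reduces all of them to one spectral gap. That gap comes from the Rankin--Selberg functional equations over a finite field, which go back to Piatetski-Shapiro.

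\smallskip
We write $\Ee$ for an average and $\lambda=\lambda_{\pi\times\pi'}$. Implied constants may depend on $\pi,\pi',C,\eta$.

\section{Proof of Corollary \ref{maincor}}

Put $D=n^2$. We use the Rankin--Selberg bound $\sum_{m\leq x}|\lambda(m)|\ll x$ (see \S\ref{secfirst}). We also use the exponent $\frac12-\frac1{D+1}$ towards the Ramanujan conjecture, valid at all places \cite{LRS}.

For squarefree $d$, define $\mu_d$ by $\sum_l\mu_d(l)l^{-s}=\prod_{p|d}L_p(\pi\times\pi',s)^{-1}$. Then $\lambda(m)1_{(m,d)=1}=(\mu_d\star\lambda)(m)$, and $\mu_d$ is supported on the divisors of $d^D$. The $D$ inverse roots at $p$ have modulus at most $p$, and by unitarity at most half of them have modulus $>1$. Hence
\begin{equation}\label{mubound}
\sum_l|\mu_d(l)|\ll d^{D/2+o(1)},\qquad\sum_l\frac{|\mu_d(l)|}l\ll d^{o(1)}.
\end{equation}
The difference to be estimated is
$$E=\frac1{\varphi(q)}\sum_{\substack{dd_3=q\\d>1}}\sum_l\mu_{d_3}(l)\sideset{}{^\star}\sum_{\chi\bmod d}\chi(l\ov a)\sum_m\lambda(m)\chi(m)V\Big(\frac{lm}X\Big),$$
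where $\chi$ runs over primitive characters. The twisted $L$-functions are entire. By their functional equation, the inner sum equals
$$\varepsilon(\chi)^D\,\frac{d^{D/2}}M\sum_m\ov{\lambda(m)\chi(m)}\,V_\pm\Big(\frac mM\Big),\qquad M=\frac{ld^D}X.$$
Here $\varepsilon(\chi)$ is the normalized Gauss sum and $\pm$ is the sign of $\chi(-1)$. The weight is $V_\pm(y)=\frac1{2\pi i}\int\widetilde V(s)\gamma_\pm(s)y^{s-1}ds$, with $\gamma_\pm$ the archimedean gamma factor. The latter is holomorphic for $\Re s<2/(D+1)$, so that for all $j,B\geq0$
\begin{equation}\label{Vpm}
y^jV_\pm^{(j)}(y)\ll_{j,B}y^{-1+1/(D+1)}(1+y)^{-B}.
\end{equation}

For $(c,d)=1$ one has
$$\sideset{}{^\star}\sum_{\chi\bmod d}\varepsilon(\chi)^D\ov\chi(c)=\prod_{p|d}\Big(\frac{p-1}{p^{1/2}}\Kl_D\big(c\,\ov{(d/p)}^{D};p\big)-\frac{(-1)^D}{p^{D/2}}\Big).$$
We detect the parity by $(1\pm\chi(-1))/2$ and expand the product. Write $d=d_1d_2$, where $d_1$ collects the primes at which the Kloosterman sum is chosen. By \eqref{mubound} and the inequality $d_1^{(D+1)/2}d_3^{D/2}\leq q^{D/2}d_1^{1/2}$, we get
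\begin{equation}\label{Ebound}
E\ll q^{\frac{D-1}2+o(1)}\max\Big(\frac{d_1}q\Big)^{1/2}|S|,\qquad S=\frac1M\sum_{(m,d_2)=1}\ov{\lambda(m)}K(m)V_\pm\Big(\frac mM\Big).
\end{equation}
The maximum is over $d_1d_2\mid q$, over $M\geq d_1^D/X$, and over admissible $K$ modulo $d_1$ of bounded complexity. By \eqref{Vpm} we always have $S\ll1$. This proves the corollary when $X\geq q^{(D+1)/2+1/8}$.

Now let $X\leq q^{(D+1)/2+1/8}$. In \eqref{Ebound}, the terms with $d_1\leq q^{1-1/(8D)}$ already save a power of $q$. For the other terms we have $M\geq q^{\nu+1/4}$, because $(D-1)/2\geq\nu+1/2$. We remove the condition $(m,d_2)=1$ by means of $\ov\mu_{d_2}$. This costs a factor $q^{o(1)}$, and replaces $M$ by some $M'\geq M/d_2^D\geq q^{\nu+1/8}$.

Next we apply a smooth partition of unity in $m$. By \eqref{Vpm}, the range $m\ll q^{\nu+1/16}$ contributes $O(q^{-1/(16(D+1))})$. To each remaining piece we apply Theorem \ref{mainthm} for the contragredients of $\pi,\pi'$. We conclude that $E\ll q^{(D-1)/2-\delta_0}$ for some $\delta_0=\delta_0(n)>0$. This is $\ll(X/q)q^{-\delta_0/2}$ for $X\geq q^{(D+1-\delta_0)/2}$, and the corollary follows.\qed

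\section{Proof of Theorem \ref{mainthm}}

\subsection{The operators attached to $K$}\label{secop}
Let $k$ be a finite field with a non-trivial additive character $\psi$. Let $G=\GL_n(k)$, let $N$ be the upper unipotent subgroup, and put $\theta(u)=\psi(\sum_iu_{i,i+1})$. Let $P$ be the stabilizer of the row vector $e_0=(0,\dots,0,1)$. We use two classical facts (see \cite{Carter,Gelfand}).
\begin{itemize}
\item The Steinberg representation $\St$ is a summand of the permutation representation of $G$ on complete flags. It is real, has dimension $|k|^\nu$, and is irreducible under $\SL_n(k)$. The $\theta$-eigenspace of $N$ in the permutation representation is a line, spanned by a unit vector $v\in\St$.
\item The representation $\mathrm{Ind}_N^P\theta$ is irreducible. It is the restriction to $P$ of any cuspidal representation of $G$, so it contains no degenerate character of $N$.
\end{itemize}
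By the irreducibility of $\mathrm{Ind}_N^P\theta$, the vectors $gv$, $g\in P/N$, are orthonormal.

Write $[x]$ for the operator $y\mapsto\ip yxx$. For a row vector $e\neq0$ and $a\in k^\times$, we define
$$\Pi_{e,a}=\sum_{\substack{g\in G/N\\eg=e_0,\ \det g=1/a}}[gv].$$
For fixed $e$ these are mutually orthogonal projections. For $h\in G$ and $t\in k^\times$ they satisfy
\begin{equation}\label{covariance}
h^{-1}\Pi_{e,a}h=\Pi_{eh,a\det h},\qquad\Pi_{te,at^n}=\Pi_{e,a},\qquad\ov{\Pi}_{e,a}=\Pi_{e,(-1)^\nu a}.
\end{equation}
The first identity is a change of variable, and the second is the case of scalar $h$. The third holds because $\ov v$ is proportional to $\mathrm{diag}(\dots,1,-1,1)v$. For a function $K$ on $k^\times$ we set
$$\sK_e=\sum_{a\in k^\times}K(a)\Pi_{e,a}\quad(e\neq0),\qquad\sK_0=0.$$

The following result will be proved in \S\ref{secsqroot}. The degree of a variety means the sum of the degrees of its components.

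\begin{proposition}\label{sqroot}
Let $k=\Ff_p$ and let $K$ be admissible of complexity $\leq C$. Let $s\geq1$ be an integer and $r=8\nu s$. There is a closed subvariety $Z_p\subset(\Aa^n_{\Ff_p})^{2r}$, of codimension $\geq s$ and degree $O(1)$, such that
$$\tr\big(\sK_{e_1}\sK_{e_2}^*\cdots\sK_{e_{2r-1}}\sK_{e_{2r}}^*\big)=O(1)$$
for all $(e_1,\dots,e_{2r})\in(\Ff_p^n)^{2r}$ outside $Z_p$. The implied constants depend only on $n,s,C$.
\end{proposition}

For squarefree $q$ we put $\St_q=\bigotimes_{p|q}\St_p$. We define $v\in\St_q$, and $\sK_e$ for $e\in\Zz^n$, as tensor products. Then $\sK_e$ has operator norm $\ll q^{o(1)}$, and for $h\in\GL_n(\Zz/q\Zz)$
\begin{equation}\label{covK}
\sK_{eh}=h^{-1}\sK'_eh,\qquad\text{where }K'(a)=K(a\det h).
\end{equation}
In \S\ref{secshort} we deduce from Proposition \ref{sqroot} a bound for very short averages.

\begin{proposition}\label{short}
Let $K$ be admissible modulo $q$, let $0<\eta\leq1$ and let $Q\geq q^\eta$. For all unit vectors $x,y\in\St_q$ we have
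$$\sum_{e\in\Zz^n,\ |e|\leq Q}|\ip{\sK_ex}y|\ll Q^nq^{-\delta},\qquad\delta\gg_n\eta^2.$$
\end{proposition}

\subsection{First transformations}\label{secfirst}
We use Whittaker models with respect to the standard character $\psi$ of $\AQ/\Qq$. We embed $\GL_{n-1}$ in the upper left corner of $\GL_n$. Integrals in the variable $h$ are over $N_{n-1}\backslash\GL_{n-1}$, and at finite places the groups of integral points have volume $1$.

Let $W_p^0,W_p'^0$ be the normalized spherical Whittaker functions of $\pi_p$ and $\widetilde\pi'_p$. By \cite[\S2]{JS},
\begin{equation}\label{flat}
\prod_p\int W_p^0(h)\ov{W_p'^0(h)}\,|\det h|^{s-1}dh=\frac{L(\pi\times\pi',s)}{L(\omega_\pi\omega_{\pi'},ns)}=:\sum_m\frac{\lambda^\flat(m)}{m^s}.
\end{equation}
When $\pi'=\widetilde\pi$ we have $0\leq\lambda^\flat\leq\lambda$, and the simple pole at $s=1$ gives
\begin{equation}\label{RS}
\sum_{m\leq x}|\lambda^\flat(m)|\ll x\qquad(x>0).
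\end{equation}
By Cauchy--Schwarz in \eqref{flat}, this bound holds for all $\pi,\pi'$. It also holds for $\lambda$, since $\lambda(m)=\sum_{l^nm'=m}l^{i\tau}\lambda^\flat(m')$ for some real $\tau$.

We make three reductions. First, it suffices to treat each fixed $V$, since the uniform boundedness principle then provides the norm $\|V\|_{C^A}$. Second, it suffices to treat $\lambda^\flat$ in place of $\lambda$: one applies that result, with $\eta/2$, to each $l\leq q^{\eta/(2n)}$, and \eqref{RS} to the larger $l$. Third, by \cite{DM} we may assume that
$$V(x)=\int_0^\infty V_1(y)U(y/x)\frac{dy}y,\qquad V_1,U\in C_c^\infty(\Rr_{>0}).$$
We put $Q=(X/q^\nu)^{1/n}\geq q^{\eta/n}$.

\subsubsection{Choice of vectors}
At every place, $\int|W(h)|^2dh$ is an invariant Hermitian form \cite{Bernstein,Baruch}. At a prime $p$ we divide it by $I_p=\int|W_p^0|^2dh$, so that $W_p^0$ is a unit vector. By \eqref{flat} and \cite{LRS}, we have $1\leq I_p\ll1$.

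At infinity, the Kirillov model contains all smooth functions that are compactly supported modulo $N_{n-1}$ (see \cite[(3.8)]{JS} and \cite[Prop.\ 5]{Jacquet}). We can therefore fix smooth vectors $\phi_\infty\in\pi_\infty$ and $\phi'_\infty\in\widetilde\pi'_\infty$ such that $W_\infty\ov{W'_\infty}(h)|\det h|^{-1}dh$ is compactly supported, and has image $V_1(y)\,dy/y$ under $y=\det h$.

Let $p\mid q$. Since $\pi_p$ is an unramified principal series, its invariants under the principal congruence subgroup of level $p$ form the permutation representation on flags over $\Ff_p$. We thus have an isometric embedding $x\mapsto W_x$ of $\St_p$ in $\pi_p$, and likewise $x\mapsto W'_x$ in $\widetilde\pi'_p$. In \S\ref{secop} we use the character $z\mapsto\psi_p(z/p)$ of $\Ff_p$. Put $a_p=\mathrm{diag}(p^{1-n},\dots,p^{-1},1)$.

\begin{lemma}\label{support}
The restriction of $W_v$ to $\GL_{n-1}(\Qq_p)$ is supported on the elements $ua_p\kappa$, where $u\in N_{n-1}(\Qq_p)$ and $\kappa\in\GL_{n-1}(\Zz_p)$, $\kappa\equiv1\bmod p$. The same holds for $W'_v$.
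\end{lemma}

\begin{proof}
By the Iwasawa decomposition it is enough to consider $W_v(a_pt\kappa)=W_{\kappa v}(a_pt)$. Here $\kappa\in\GL_{n-1}(\Zz_p)$ and $t=\mathrm{diag}(p^{j_1},\dots,p^{j_n})$ with $j_n=0$. The linear form $x\mapsto W_x(a_pt)$ transforms under $N(\Zz_p)$ by the character $\psi_p(\sum_ip^{j_i-j_{i+1}-1}u_{i,i+1})$. So it vanishes on $\St_p$ unless $j_1\geq\dots\geq j_n$. If moreover $t\neq1$, this is a degenerate character of $N(\Ff_p)$, and the form vanishes on the span of $Pv$. If $t=1$, the form is a multiple of $\ip xv$, and $\ip{\kappa v}v=0$ unless $\kappa\bmod p$ lies in $N$.
\end{proof}

In particular the restrictions of $W_v$ and $W'_v$ are proportional. As $|\det a_p|_p=p^\nu$ and $I_p\geq1$, the number
$$c_q=\prod_{p|q}\int W_v(h)\ov{W'_v(h)}\,|\det h|^{-1}dh$$
satisfies $|c_q|\geq q^{-\nu}$.

For $x\in\St_q$, let $\phi_x\in\pi$ be the cusp form with components $\phi_\infty$, $x$, and $W_p^0$ for $p\nmid q$. Define $\Phi:\GL_n^+(\Rr)\to\St_q$ by
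$$\phi_x(g)=q^{\nu/2}\ip x{\Phi(g)},$$
and define $\phi'_x$ and $\Phi'$ in the same way from $\widetilde\pi'$. Positive scalars act on $\Phi$ by a unitary character. With $\mathcal X=\SL_n(\Zz)\backslash\SL_n(\Rr)$, we have
\begin{equation}\label{Phi}
\Phi(\gamma g)=\gamma\Phi(g)\quad(\gamma\in\SL_n(\Zz)),\qquad\int_{\mathcal X}\|\Phi(g)\|^2dg\ll\|\phi_\infty\|^2.
\end{equation}
For the second statement, note that $\|\Phi\|^2$ is the average of $|\phi_x|^2$ over an orthonormal basis, and that this average is invariant under $\GL_n(\widehat\Zz)$.

\subsubsection{The period}
Define $\omega$ on $\Qq^\times\backslash\AQ^\times=\Rr_{>0}\times\widehat\Zz^\times$ by $\omega(y,u)=U(Q^ny)K(u^{-1}\bmod q)$. With $db$ a left Haar measure, put
$$J=\int_{P(\Qq)\backslash P(\AQ)}\phi_v(b)\ov{\phi'_v(b)}\,\omega(\det b)\,db.$$
The Whittaker expansion unfolds this to
\begin{equation}\label{unfold}
J=\int W_{\phi_v}(h)\ov{W_{\phi'_v}(h)}\,\omega(\det h)\,|\det h|^{-1}dh=c_q\sum_{(m,q)=1}\lambda^\flat(m)K(\beta m)V\Big(\frac mX\Big),
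\end{equation}
where $\beta\equiv(q/p)^{-\nu}\bmod p$ for $p\mid q$. To see the second equality, suppose that $\det h$ equals $y$ at infinity and has the valuations of $m$ away from $q$. By Lemma \ref{support} it lies in $p^{-\nu}(1+p\Zz_p)$ for $p\mid q$. Dividing it by the rational number $mq^{-\nu}$ gives $\omega(\det h)=U(yX/m)K(\beta m)$.

We may replace $K(m)$ by $K(\ov\beta m)$ from the start. It therefore remains to prove that
\begin{equation}\label{Jgoal}
J\ll Q^nq^{-\delta},\qquad\delta\gg_n\eta^2.
\end{equation}

\subsection{Bounding $J$}
Let $P^+$ denote the elements of $P$ of positive determinant. Then $P(\Qq)\backslash P(\AQ)$ is the quotient of $P^+(\Rr)\times P(\widehat\Zz)$ by $P^+(\Zz)$. Integrating over $P(\widehat\Zz)$ first, we find
$$J=\frac{q^\nu}{[P(\Zz/q\Zz):N(\Zz/q\Zz)]}\int_{P^+(\Zz)\backslash P^+(\Rr)}U(Q^n\det b)\ip{\sK_{e_0}\Phi'(b)}{\Phi(b)}\,db.$$
The factor in front is $q^{o(1)}$.

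We apply the $L^1$ Sobolev inequality on $\SO(n)^2$ to the function $(\kappa_1,\kappa_2)\mapsto\ip{\sK_{e_0}\Phi'(b\kappa_2)}{\Phi(b\kappa_1)}$. Differentiation only replaces $\phi_\infty,\phi'_\infty$ by finitely many other smooth vectors. Put $g=(\det b)^{-1/n}b\kappa_1$. Then $db\,d\kappa_1$ gives a Haar measure on $\SL_n(\Rr)$, and $|e_0g|=(\det b)^{-1/n}\asymp Q$. We absorb $\kappa_1^{-1}\kappa_2$ into $\phi'_\infty$.

The cosets $P^+(\Zz)\backslash\SL_n(\Zz)$ correspond to the primitive vectors $e=e_0\gamma$. By \eqref{covK} and \eqref{Phi}, we obtain
\begin{equation}\label{Jfolded}
J\ll q^{o(1)}\sup\int_{\mathcal X}\sum_{\substack{e\in\Zz^n\\|eg|\ll Q}}|\ip{\sK_e\Phi'(g)}{\Phi(g)}|\,dg,
\end{equation}
where the supremum is over smooth vectors $\phi_\infty,\phi'_\infty$ of norm $O(1)$.

Let $\mathcal N(g,R)$ be the number of $e\in\Zz^n$ with $|eg|\leq R$, and let $\mathcal N^\star(g,R)$ count the primitive ones. The next lemma controls the cusp.

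\begin{lemma}\label{cusp}
For all $R>0$ we have $\int_{\mathcal X}\|\Phi(g)\|^2\mathcal N^\star(g,R)\,dg\ll q^{o(1)}R^n\|\phi_\infty\|^2$, and similarly for $\Phi'$.
\end{lemma}

\begin{proof}
Reverse the steps above. Up to a constant, the integral is an average of
$$\int|W_{\kappa\phi_x}(h)|^2\,1_{|\det h|\geq R^{-n}}\,|\det h|^{-1}dh$$
over $\kappa\in\SO(n)$ and over $x$ in an orthonormal basis. Let $h_S$ be the component of $h$ at the places dividing $q\infty$. By \eqref{flat} and \eqref{RS} for $\pi\times\widetilde\pi$, the integral over the other places is at most $\sum_{m\leq R^n|\det h_S|}\lambda^\flat(m)\ll R^n|\det h_S|$. The factor $|\det h_S|$ cancels, and the total is $\ll R^n\|\phi_\infty\|^2\prod_{p|q}I_p$.
\end{proof}

Let $m_1\leq\dots\leq m_n$ be the successive minima of $\Zz^ng$, and let $0<z\leq1$ be a parameter.

Suppose that $m_1\geq z$. If the rows of $g$ form a reduced basis, then $|eg|\ll Q$ implies $|e|\ll Q/z$. By Proposition \ref{short} and \eqref{Phi}, such $g$ contribute $\ll Q^nz^{-n}q^{-\delta}$ to the integral in \eqref{Jfolded}, with $\delta\gg_n\eta^2$.

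Suppose that $m_1<z$, so that $\mathcal N^\star(g,z)\geq1$. Recall that $\mathcal N(g,R)\asymp\prod_i\max(1,R/m_i)$ and $\prod_im_i\asymp1$. Separating the cases $m_n\leq Q$ and $m_n>Q$, we see that
$$\mathcal N(g,O(Q))\ll Q^n\mathcal N^\star(g,z)+Q^{n-1}\mathcal N(g,1).$$
Moreover $\mathcal N(g,1)=1+\sum_{l\geq1}\mathcal N^\star(g,1/l)$. Each term in \eqref{Jfolded} is $\ll q^{o(1)}(\|\Phi\|^2+\|\Phi'\|^2)$. By Lemma \ref{cusp}, such $g$ contribute $\ll q^{o(1)}(Q^nz^n+Q^{n-1})$.

The choice $z^n=q^{-\delta/2}$ gives \eqref{Jgoal}. Theorem \ref{mainthm} is thus reduced to Proposition \ref{short}.

\subsection{Proof of Proposition \ref{short}}\label{secshort}
We begin with a counting lemma.

\begin{lemma}\label{count}
Let $d$ be squarefree and $B\geq1$. For each $p\mid d$, let $Z_p\subset\Aa^M_{\Ff_p}$ have codimension $\geq s$ and degree $O(1)$. The proportion of integer points of $[-B,B]^M$ that reduce into $Z_p$ for all $p\mid d$ is $\ll_M d^{o(1)}\min(d,B)^{-s/2}$.
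\end{lemma}

\begin{proof}
By the Schwartz--Zippel lemma, $Z_p$ contains $O(|S|^{M-s})$ points of $S^M$, for any $S\subset\Ff_p$. If $d$ has a prime factor $p>B^{1/2}$, we use only this prime. Otherwise $d$ has a divisor $d'$ with $\min(d,B^{1/2})\leq d'\leq B$. The Chinese Remainder Theorem then bounds the proportion by $O(d'^{-s+o(1)})$.
\end{proof}

Let $f$ be uniformly distributed on the primitive vectors of $[-B,B]^n$, where $B=q^{\eta/4}$. Fix a finite symmetric generating set of $\SL_n(\Zz)$ that contains $1$. Independently of $f$, let $\gamma$ be a product of $\lfloor c_1\eta\log q\rfloor$ independent random generators. We take $c_1=c_1(n)>0$ so small that $\|\gamma\|\leq q^{\eta/4}$.

\subsubsection{The average over $f$ and $\gamma$}
Let $q'\mid q$ with $q'\geq q^{1/2}$, let $K$ be admissible modulo $q'$, and let $x,y\in\St_{q'}$ be unit vectors. We claim that
\begin{equation}\label{fgamma}
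\Ee_{f,\gamma}|\ip{\sK_{f\gamma}x}y|^2\ll q^{-\delta_1}
\end{equation}
for some $\delta_1$ with $\eta^2\ll_n\delta_1\leq\eta$.

Give $\End(\St_{q'})$ the Hilbert--Schmidt inner product, and define $\mcS(Y)=\Ee_f\,\sK_fY\sK_f^*$. Take $s=\lceil16\nu/\eta\rceil$ and $r=8\nu s$. Then
\begin{equation}\label{schatten}
\tr\big((\mcS\mcS^*)^r\big)=\Ee_{f_1,\dots,f_{2r}}\big|\tr(\sK_{f_1}\sK_{f_2}^*\cdots\sK_{f_{2r}}^*)\big|^2\ll q^{o(1)}\sum_{d|q'}d^{2\nu}\min(d,B)^{-s/2}\ll q^{o(1)}.
\end{equation}
Indeed, the trace of a word is a product over $p\mid q'$. By Proposition \ref{sqroot} each factor is $O(1)$ outside $Z_p$, and it is always $O(p^\nu)$. We then apply Lemma \ref{count}, and use $\min(d,B)\geq d^{\eta/4}$.

The congruence quotients of $\SL_n(\Zz)$ have a uniform spectral gap, by the theorems of Selberg for $n=2$ and Kazhdan for $n\geq3$ (see \cite{Lubotzky}). The only invariants of $\SL_n(\Zz)$ in $\End(\St_{q'})$ are the scalars. Hence, for some $c_2=c_2(n)>0$,
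\begin{equation}\label{mixing}
\|\Ee_\gamma[\gamma x]\|_{\mathrm{op}}\ll q^{-c_2\eta}.
\end{equation}
For any $Y$ of Hilbert--Schmidt norm $1$, this gives
$$\Ee_\gamma|\ip{[\gamma x]}Y|^2\leq\Ee_\gamma\|Y\gamma x\|^2=\tr\big(Y^*Y\,\Ee_\gamma[\gamma x]\big)\ll q^{-c_2\eta}.$$

By \eqref{covK}, the left side of \eqref{fgamma} is $\Ee_\gamma\ip{\mcS[\gamma x]}{[\gamma y]}\leq\Ee_\gamma\|\mcS[\gamma x]\|$. We use Jensen's inequality and expand in an orthonormal eigenbasis of $\mcS^*\mcS$. By the last display and \eqref{schatten},
$$\big(\Ee_\gamma\|\mcS[\gamma x]\|\big)^{2r}\leq\Ee_\gamma\ip{(\mcS^*\mcS)^r[\gamma x]}{[\gamma x]}\ll q^{-c_2\eta}\tr\big((\mcS^*\mcS)^r\big)\ll q^{-c_2\eta+o(1)}.$$
Since $r\ll_n1/\eta$, this proves \eqref{fgamma}.

\subsubsection{Covering the box}
We return to the modulus $q$, and put $F(e)=|\ip{\sK_ex}y|^2\ll q^{o(1)}$. Let $g$ be an integral $n\times n$ matrix such that $d=(\det g,q)\leq q^{1/2}$. Expand $x$ and $y$ along an orthonormal basis of the factor $\St_d$, on which $\sK_e$ has squared Hilbert--Schmidt norm $\ll d^{\nu+o(1)}$. By Cauchy--Schwarz, \eqref{covK}, and \eqref{fgamma} for $q'=q/d$, we get
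\begin{equation}\label{fixedg}
\Ee_{f,\gamma}F(f\gamma g)\ll d^\nu q^{-\delta_1+o(1)}.
\end{equation}

There is $1\leq R\ll q^{\eta/2}$ such that $R\leq|f\gamma|<2R$ with probability $\gg1/\log2q$. Let the entries of $g$ be independent uniform integers in $[-L,L]$, where $L=C_1Q/R$ and $C_1=C_1(n)$ is large. Note that $L\gg C_1q^{\eta/2}\gg C_1R$.

Let $f'$ be primitive with $|f'|\asymp R$, and let $m$ be an integer with $|m|\leq Q$. The hyperplane $f'z=m$ has distance $O(L/C_1)$ from the origin. Its integer points form a translate of a lattice of covolume $|f'|$, which has a fundamental domain of diameter $O(R)$. So $\gg L^{n-1}/R$ of them lie in $[-L,L]^n$. Applying this to each column of $g$, we see that $f'g$ takes each value $e$ with $|e|\leq Q$ with probability $\gg Q^{-n}$. Since $F\geq0$, it follows that
$$Q^{-n}\sum_{|e|\leq Q}F(e)\ll(\log2q)\,\Ee_g\Ee_{f,\gamma}F(f\gamma g).$$

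Put $\delta_2=\delta_1/(2\nu)$. By Lemma \ref{count} with $s=1$, the event $(\det g,q)>q^{\delta_2}$ has probability $\ll q^{-\delta_2/2+o(1)}$. For the other $g$ we use \eqref{fixedg}. Thus $\sum_{|e|\leq Q}F(e)\ll Q^nq^{-\delta_2/2+o(1)}$, and Proposition \ref{short} follows by Cauchy--Schwarz.\qed

\section{Square-root cancellation for traces of words}\label{secsqroot}

It remains to prove Proposition \ref{sqroot}. We keep the notation of \S\ref{secop}, with $k$ an arbitrary finite extension of $\Ff_p$. We may assume $p>n$, since for bounded $p$ one can take $Z_p=\emptyset$. Averages over vectors are over the non-zero vectors of $k^n$, and $\End(\St)$ carries the Hilbert--Schmidt norm.

\subsection{A spectral gap}
Fix $\xi\in k^\times$. Consider the orthogonal projections $\mcP_e$ on $\End(\St)$, and their average $\mcM$, given by
$$\mcP_e(Y)=\sum_a\Pi_{e,\xi a}Y\Pi_{e,a},\qquad\mcM=\Ee_e\mcP_e.$$

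\begin{proposition}\label{gap}
If $\tr Y=0$, then $\|\mcM Y\|\ll_n|k|^{-1/4}\|Y\|$.
\end{proposition}

We will write $\mcM$ as the average of a second family of projections, and show that the two families are almost orthogonal. Let $f_0={}^t(1,0,\dots,0)$. For a column vector $f\neq0$ put
$$\Pi^\vee_{f,a}=\sum_{\substack{g\in G/N\\gf_0=f,\ \det g=1/a}}[gv].$$
An automorphism of $G$ that preserves $N$ carries $P$ to the stabilizer of $f_0$. So for fixed $f$ the vectors $gv$ occurring here are again orthonormal. We also have $h^{-1}\Pi^\vee_{f,a}h=\Pi^\vee_{h^{-1}f,a\det h}$. Define $\mcP_f^\vee$ and $\mcM^\vee$ from $\Pi^\vee$ as above.

\begin{lemma}\label{duality}
We have $\|\mcM-\mcM^\vee\|_{\mathrm{op}}\leq2/(|k|-1)$.
\end{lemma}

\begin{proof}
For a character $\chi$ of $k^\times$, put $\chi_e=\sum_a\chi(a)\Pi_{e,a}$ and $\chi_f^\vee=\sum_a\chi(a)\Pi^\vee_{f,a}$. Then $\mcP_e(Y)=\Ee_\chi\ov\chi(\xi)\chi_eY\chi_e^*$, and similarly for $\mcP^\vee_f$. So it suffices to show that, for $\chi\neq1$,
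\begin{equation}\label{kraus}
\sum_{e\neq0}\chi_eY\chi_e^*=\sum_{f\neq0}\chi_f^\vee Y(\chi_f^\vee)^*.
\end{equation}
Let $\widehat\chi_f=|k|^{-n/2}\sum_{e\neq0}\psi(ef)\chi_e$. Both $T_f=\widehat\chi_f$ and $T_f=\chi_f^\vee$ satisfy
$$h^{-1}T_fh=\ov\chi(\det h)T_{h^{-1}f}\qquad(h\in G).$$
View such a $T_f$ as a kernel on pairs of flags $(F,F')$. It vanishes whenever the determinant is surjective on the stabilizer of $(F,F',f)$.

Choose a basis adapted to both flags. If a coordinate of $f$ vanishes, then scaling the corresponding basis vector shows that the determinant is surjective. If the flags are not opposite, some root subgroup preserves both, and we can use it to make a coordinate of $f$ vanish. The remaining triples form a single $G$-orbit. Hence $\widehat\chi_0=0$, and $\widehat\chi_f=c\,\chi_f^\vee$ for $f\neq0$, with $c$ independent of $f$.

Parseval's identity now gives \eqref{kraus} with a factor $|c|^2$ on the right. Taking the trace with $Y=1$ shows that $|c|=1$.
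\end{proof}

Let $H=\GL_{n-1}(k)$, with centre $Z$, and let $f_1={}^te_0$. We denote by $Y^Z$ the average of the conjugates of $Y$ under $Z$.

\begin{lemma}\label{angle}
For all $Y$ we have $|\ip{\mcP_{e_0}Y}{\mcP^\vee_{f_1}Y}|\leq\|Y^Z\|^2+O_n(|k|^{-1/2}\|Y\|^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the Gelfand--Graev representation of $H$, with its orthonormal basis $hv_0$, $h\in H/N_{n-1}$. It contains each generic irreducible representation $\rho$ of $H$ exactly once. Define $w$ by $w^{-1}=\left(\begin{smallmatrix}0&1\\1_{n-1}&0\end{smallmatrix}\right)$. The maps
$$\iota:hv_0\mapsto hv,\qquad\iota':hv_0\mapsto hwv$$
are isometric $H$-embeddings of $\mathcal I$ in $\St$. Their images are those of $\sum_a\Pi_{e_0,a}$ and $\sum_a\Pi^\vee_{f_1,a}$. Write $\mcP_{e_0}Y=\iota A\iota^*$ and $\mcP^\vee_{f_1}Y=\iota'A'\iota'^*$, and put $\Gamma=\iota'^*\iota$. The inner product in the lemma is then $\ip{\Gamma A\Gamma^*}{A'}$.

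The contraction $\Gamma$ commutes with $H$, so it acts on each $\rho$ by a scalar $\gamma(\rho)$. Let $m_\chi$ be the unitary operator $hv_0\mapsto\ov\chi(\det h)hv_0$. It maps $\rho$ to $\rho\otimes\chi$, and conjugation by it multiplies both $A$ and $A'$ by $\chi(\xi)$. We may therefore replace $\Gamma$ by $m_\chi^*\Gamma m_\chi$ and average over $\chi$. In terms of the blocks of $A$ and $A'$, this gives
\begin{equation}\label{blocks}
\ip{\Gamma A\Gamma^*}{A'}=\sum_{\rho,\rho'}\kappa(\rho,\rho')\ip{A_{\rho\rho'}}{A'_{\rho\rho'}},\qquad\kappa(\rho,\rho')=\Ee_\chi\,\gamma(\rho\otimes\chi)\ov{\gamma(\rho'\otimes\chi)}.
\end{equation}
We have $|\kappa|\leq1$, and both projections commute with conjugation by $Z$. So the pairs with equal central characters contribute at most $\|Y^Z\|^2$. It remains to show that $\kappa(\rho,\rho')\ll_n|k|^{-1/2}$ when the central characters differ.

We have $\Gamma v_0=\sum_h\ip v{hwv}hv_0$. In terms of the normalized Bessel functions, such as $\mathcal J_{\St}(g)=\ip{gv}v$, it follows that
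$$\gamma(\rho)=\sum_{h\in N_{n-1}\backslash H}\mathcal J_{\St}\begin{pmatrix}0&1\\h&0\end{pmatrix}\ov{\mathcal J_\rho(h)}.$$
This is the gamma factor of $\St\times\widetilde\rho$. Gamma factors are multiplicative \cite{SZ}, and are given by Gauss sums for cuspidal pairs \cite{YZ}; the resulting formula for generic pairs is in \cite{Zelingher}. In our case it reads as follows. The cuspidal support of $\rho$ is described by an \'etale $k$-algebra $E$ of rank $n-1$ and a character $\alpha$ of $E^\times$, whose restriction to $k^\times$ is the central character of $\rho$. Then
$$\gamma(\rho\otimes\chi)=c_\rho\,\chi(\pm1)\Big(|k|^{-\frac{n-1}2}\sum_{x\in E^\times}\alpha(x)\chi(\mathrm Nx)\psi(\mathrm{Tr}\,x)\Big)^n,$$
where $|c_\rho|=1$ and the sign depends only on $n$.

Expanding the power, we get $\gamma(\rho\otimes\chi)=c_\rho\chi(\pm1)|k|^{-1/2}\sum_a\Kl_\rho(a)\chi(a)$, where
$$\Kl_\rho(a)=|k|^{\frac12-\nu}\sum_{\substack{x_1,\dots,x_n\in E^\times\\\mathrm N(x_1\cdots x_n)=a}}\alpha(x_1\cdots x_n)\psi(\mathrm{Tr}(x_1+\dots+x_n)).$$
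Hence $|\kappa(\rho,\rho')|=|k|^{-1}\big|\sum_a\Kl_\rho(a)\ov{\Kl_{\rho'}(a)}\big|$.

By \cite[4.1.1, 7.4.1, \S8.8]{Katz}, $\pm\Kl_\rho$ is the trace function of a lisse sheaf on $\Gm$ of rank $2\nu$, pure of weight $0$. This sheaf is totally wild at $\infty$ with Swan conductor $1$, hence geometrically irreducible. It is tame at $0$, where its characters are the Frobenius conjugates of the components of $\alpha$, each repeated $n$ times. These characters determine $\alpha|_{k^\times}$. So if the central characters of $\rho$ and $\rho'$ differ, the two sheaves are not geometrically isomorphic. Deligne's theorem then gives $\kappa(\rho,\rho')\ll_n|k|^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $\|Y\|=1$. By Lemma \ref{duality},
$$\|\mcM Y\|^2=\Ee_{e,f}\ip{\mcP_eY}{\mcP_f^\vee Y}+O(|k|^{-1}).$$
The pairs with $ef=0$ contribute $O(|k|^{-1})$. The projections depend only on the lines through $e$ and $f$, and $G$ is transitive on the remaining pairs of lines. By Lemma \ref{angle},
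$$\|\mcM Y\|^2\leq\Ee_{g\in G}\|(gYg^{-1})^Z\|^2+O_n(|k|^{-1/2}).$$
By Schur's lemma, the average is at most the maximum of $\dim\sigma^Z/\dim\sigma$ over the irreducible constituents $\sigma$ of the space of traceless operators.

Let $X$ be one of the $2(n-1)$ root subgroups in the last row or column. Then $Z$ permutes the non-trivial characters of $X$ simply transitively. So $\sigma^Z\cap\sigma^X$ has codimension at most $\dim\sigma/(|k|-1)$ in $\sigma^Z$. These root subgroups generate $\SL_n(k)$, which has no invariants in $\sigma$. Hence $\dim\sigma^Z\leq2(n-1)\dim\sigma/(|k|-1)$, and the proposition follows.
\end{proof}

\subsection{Sums of products}
From now on $K$ denotes the trace function over $k$ of the admissible sheaf $\mcF$. The following lemma is the only place where conditions (a) and (b) of Definition \ref{admissible} are used.

\begin{lemma}\label{products}
There is a set $\Xi\subset\ov\Ff_p^\times$ of size $O_{n,C}(1)$ with the following property. Let $K_1,\dots,K_m\in\{K,\ov K\}$ and $a_1,\dots,a_m\in k^\times$. Suppose that for some $i$ we have $a_i/a_j\notin\Xi$ for all $j\neq i$. Then
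$$\Ee_{t\in k^\times}\prod_jK_j(a_jt^n)\ll_{m,n,C}|k|^{-1/2}.$$
\end{lemma}

\begin{proof}
Let $\mcG_j$ be the pull-back of $\mcF$, or of its dual, by $t\mapsto a_jt^n$. By Deligne's theorem it suffices to show that $\bigotimes_j\mcG_j$ has no geometrically trivial constituent.

In case (a), let $S$ be the set of ramified points of $\mcF$ in $\Gm$, and take $\Xi=SS^{-1}$. The geometric constituents of $\mcG_i$ are permuted transitively by the $n$-th roots of unity. So each of them is ramified at some $t$ with $a_it^n\in S$. The other $\mcG_j$ are unramified at all such $t$. Hence the dual of no constituent of $\mcG_i$ occurs in their tensor product.

In case (b) we may assume that $\mcF$ is unramified on $\Gm$, and we argue as in the Goursat--Kolchin--Ribet criterion. Let $\Ad\mcF$ be the sheaf given by the Lie algebra of the geometric monodromy group, and let $\mathcal A$ be its pull-back by $t\mapsto t^n$. Then $\mathcal A$ is geometrically irreducible of rank $>1$. So the sum $\Sigma$ of its Swan conductors at $0$ and $\infty$ is positive, and it is $O_{n,C}(1)$. If $\mathcal A$ is geometrically invariant under a dilation of order $j$, then it descends along $t\mapsto t^j$, and so $j\mid\Sigma$. We take for $\Xi$ the group of $\Sigma$-th roots of unity.

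The geometric monodromy group of $\bigoplus_j\mcG_j$ has a semisimple Lie algebra. This algebra acts on each $\mcG_j$ through one simple ideal $\mathfrak h_j$. If $\mathfrak h_i=\mathfrak h_j$, then $\Ad\mcG_i\simeq\Ad\mcG_j$, and so $a_i/a_j\in\Xi$. Thus $\mathfrak h_i$ acts trivially on $\mcG_j$ for $j\neq i$, while it has no invariants in $\mcG_i$. It therefore has none in the tensor product.
\end{proof}

\subsection{Moments}
For $\mathbf e=(e_1,\dots,e_{2r})$ put $\tau(\mathbf e;k)=\tr(\sK_{e_1}\sK_{e_2}^*\cdots\sK_{e_{2r}}^*)$.

\begin{proposition}\label{moments}
For $r=8\nu s$ we have $\Ee_{\mathbf e}|\tau(\mathbf e;k)|^{2s}\ll_{n,s,C}1$.
\end{proposition}

\begin{proof}
The moment equals $\tr((\mcT\mcT^*)^r)$, where $\mcT=\Ee_e(\sK_e\otimes\ov\sK_e)^{\otimes s}$ acts on $\St^{\otimes2s}$ with norm $O(1)$. To a perfect matching of the $2s$ factors we attach the tensor obtained by placing the $G$-invariant vector of $\St\otimes\St$ on each pair. We will show that
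\begin{equation}\label{smallT}
\|\mcT x\|\ll|k|^{-1/8}
\end{equation}
for every unit vector $x$ orthogonal to these $O_s(1)$ tensors. This suffices, since then $\tr((\mcT\mcT^*)^r)\ll1+|k|^{2s\nu-r/4}\ll1$.

Replace $e$ by $te$ and average over $t\in k^\times$. By \eqref{covariance},
$$\mcT=\Ee_e\sum_{\mathbf a}c(\mathbf a)\Pi_{e,\mathbf a},\qquad\Pi_{e,\mathbf a}=\bigotimes_{j=1}^{2s}\Pi_{e,a_j},\qquad c(\mathbf a)=\Ee_t\prod_{j=1}^sK(a_{2j-1}t^n)\ov K((-1)^\nu a_{2j}t^n).$$
Call a \emph{pattern} the choice, for each $j$, of an index $j'\neq j$ and of an element $\xi_j\in k^\times\cap\pm\Xi$. There are $O(1)$ patterns. For a given pattern, let $R_e$ be the sum of the $\Pi_{e,\mathbf a}$ over those $\mathbf a$ with $a_j=\xi_ja_{j'}$ for all $j$. Define the seminorm $\|x\|_R=(\Ee_e\|R_ex\|^2)^{1/2}\leq\|x\|$. By Lemma \ref{products},
$$\|\mcT x\|^2\leq\Ee_e\sum_{\mathbf a}|c(\mathbf a)|^2\|\Pi_{e,\mathbf a}x\|^2\ll|k|^{-1}+\sum_{\text{patterns}}\|x\|_R^2.$$

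Fix a pattern, and let $\Omega_j$ be the projection on the invariant line in the factors $j,j'$. Identify these two factors with $\End(\St)$ by means of the real structure. Then $R_e$ is dominated by the projection $\mcP_e$ with $\xi=(-1)^\nu\xi_j$, acting on these factors. By Proposition \ref{gap},
\begin{equation}\label{omega}
\|y-\Omega_jy\|_R\ll|k|^{-1/8}\|y\|\qquad\text{for all }y\text{ and all }j.
\end{equation}
If two of the pairs $\{i,i'\}$ and $\{j,j'\}$ share exactly one element, then $\|\Omega_i\Omega_j\|_{\mathrm{op}}=1/\dim\St$. Otherwise the pairs form a perfect matching, and $\Omega_1\cdots\Omega_{2s}x=0$. In both cases, repeated use of \eqref{omega} gives $\|x\|_R\ll|k|^{-1/8}$. This proves \eqref{smallT}.
\end{proof}

\subsection{Stratification}
We need the following case of the stratification theorem of \cite[\S2]{FKMS}, which is based on \cite{Xu}. Complexity is meant in the sense of \cite{QST}.

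\begin{lemma}\label{xu}
Let $\mathcal K$ be a constructible $\ell$-adic complex on $\Aa^M_{\Ff_p}$, mixed with integral weights and of complexity $O(1)$. Suppose that its trace function satisfies $\sum_{x\in k^M}|t_{\mathcal K}(x;k)|^{2s}\ll|k|^M$ for all finite extensions $k/\Ff_p$. Then $t_{\mathcal K}(x;\Ff_p)=O(1)$ outside a closed subvariety of dimension $\leq M-s$ and degree $O(1)$.
\end{lemma}

We briefly recall why this holds. By \cite{QST}, $\Aa^M$ is a union of $O(1)$ smooth strata of bounded degree, on which the cohomology sheaves are lisse of bounded rank. On a stratum $S$, write the class of $\mathcal K$ as an integral combination of distinct irreducible pure sheaves. If no positive weight occurs, then $t_{\mathcal K}=O(1)$ on $S$. Otherwise, the orthogonality relations and H\"older's inequality show that $S$ contributes $\gg|k|^{\dim S+s}$ to the moment for infinitely many $k$. This forces $\dim S\leq M-s$.

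It remains to see that $\tau$ is the trace function of such a complex. On each $k$ we use the additive character obtained from that of $\Ff_p$ by the trace. In the permutation representation on flags we have $[v]=|N|^{-1}\sum_{u\in N}\ov\theta(u)u$. Hence
$$\tau(\mathbf e;k)=|k|^{-4r\nu}\sum_{(g_i),(u_i),F}\ \prod_{i=1}^{2r}K_i(1/\det g_i)\,\ov\theta(u_i),$$
where $K_i$ is alternately $K$ and $\ov K$. The sum is over $g_i\in G$, $u_i\in N$ and complete flags $F$ such that
$$e_ig_i=e_0\quad(1\leq i\leq2r),\qquad(g_1u_1g_1^{-1})\cdots(g_{2r}u_{2r}g_{2r}^{-1})F=F.$$
These are the $k$-points of the fibre at $\mathbf e$ of a morphism defined over $\Zz$, which depends only on $n$ and $r$. The summand is the trace function of a tensor product of pull-backs of $\mcF$, of its dual (both extended by zero), and of an Artin--Schreier sheaf.

So $\tau$ is the trace function of an integral Tate twist of a direct image with compact supports. This complex is mixed with integral weights by Deligne's theorem, and it has complexity $O_{n,r,C}(1)$ by \cite{QST}. Proposition \ref{moments} and Lemma \ref{xu} now give Proposition \ref{sqroot}, and with it Theorem \ref{mainthm}.\qed

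\end{document}
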